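# The Kirwan problem for linear hyperkähler quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an orbifold hyperkähler quotient of a quaternionic vector space by a compact connected group. We show that the Kirwan map of $X$ need not be surjective, and we prove a surjectivity theorem that holds for every such $X$. The integral $K$-theory and the rational cohomology of $X$ are spanned by families of classes indexed by the nilpotent orbits of the complexified group. The family of the zero orbit is the image of the Kirwan map. It follows that $K^1(X)=0$, that $K^0(X)$ is free, and that $X$ has no odd rational cohomology. For cotangent representations we determine all relations, and hence the kernel and cokernel of the Kirwan map. We also give a rank criterion that implies rational Kirwan surjectivity and is equivalent to it for large multiplicities.

## 1. Introduction

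### 1.1. The problem

Let $U$ be a compact connected Lie group with complexification $G$, and let $\mathcal N\subset\mathfrak g$ be the nilpotent cone. Let $V$ be a quaternionic representation of $U$. We regard it as a complex symplectic representation of $G$, with moment map $\langle\mu(v),\xi\rangle=\frac12\omega(\xi v,v)$. The *cotangent case* is $V=N\oplus N^*$, where $\langle\mu(x,y),\xi\rangle=\langle y,\xi x\rangle$.

Fix a character $\theta$ of $G$, and write $\theta$ also for its differential. A vector is *semistable* if some polynomial $p$ satisfying $p(gv)=\theta(g)^np(v)$, with $n>0$, does not vanish on it. Put
$$Y=\mu^{-1}(0)\cap V^{ss},\qquad X=[Y/G].$$
We call $\theta$ *regular* if $G$ acts on $Y$ with finite stabilizers, and we assume this whenever we discuss $X$. By the Kempf–Ness theorem, $X$ is the hyperkähler quotient of $V$ by $U$ at $(\theta,0,0)$. Its orbifold $K$-theory is $K^*(X)=K_U^*(Y)$, which is ordinary $K$-theory when the action is free. The *Kirwan maps* are
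$$\kappa:R(U)\to K^*(X),\qquad \kappa:H^*(BU;\mathbb Q)\to H^*(X;\mathbb Q).$$

For ordinary symplectic quotients, the Kirwan map is surjective in rational cohomology (Kirwan [Ki]) and in integral $K$-theory (Harada–Landweber [HL1]). For tori its kernel was computed by Tolman–Weitsman [TW] and, in $K$-theory, by Harada–Landweber [HL2]. The hyperkähler analogue is a long-standing problem. Surjectivity was conjectured for circle compact quotients (see [HP]), and Morse-theoretic approaches were developed in [JKK, HW, FJMR].

### 1.2. Previous results

Surjectivity is known for tori (Konno [Ko1], Hausel–Sturmfels [HS]) and for hyperpolygon spaces (Konno [Ko2]). The strongest nonabelian result is that of McGerty and Nevins [MN1], who proved it for smooth Nakajima quiver varieties, in both cohomology and $K$-theory.

McGerty and Nevins also showed that surjectivity fails for a quotient of the nonlinear space $T^*(SL_n\times\mathbb C^n)$, and they noted the lack of a general description of the image [MN2]. A failure for quivers with symmetrizers, outside our setting, appears in [VV].

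In rational cohomology, the kernel is described by abelianization in [HP]. For quivers it is described through Coulomb branches in the recent preprint [OA]. For symplectic resolutions, the vanishing of odd rational cohomology is due to Kaledin [Kal].

To our knowledge, the surjectivity question for general linear actions was open, and no generating set was known in that generality.

### 1.3. New results

**Theorem A.** *Hyperkähler Kirwan surjectivity fails for linear actions, in both $K$-theory and rational cohomology.*

1. *For $k\ge2$, the cotangent bundle of the smooth quadric of dimension $2k-2$ is a free hyperkähler quotient of $\mathbb H^{2k+2}$ by $SU(2)\times U(1)$, and $\kappa$ is not surjective.*
2. *There are free quotients of $T^*N$ by $U(2)\times U(1)$ for which the Kähler quotient of $N$ is nonempty, smooth and projective, and $\kappa$ is not surjective.*

To describe the missing classes, fix a maximal torus $T\subset G$ that complexifies one of $U$, with Weyl group $W$. A *datum* is a pair $(\lambda,h)$ of cocharacters of $T$ such that $h$ is the neutral element of an $\mathfrak{sl}_2$-triple in the centralizer $\mathfrak g^\lambda$. We allow $h=0$.

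Give a weight $\chi$ the bidegree $(\langle\chi,\lambda\rangle,\langle\chi,h\rangle)$, and order bidegrees lexicographically. In the cotangent case put
$$N_1=N^{\ge(0,-1)},\qquad N_2=N^{\ge(0,1)},\qquad \mathfrak a=\mathfrak g^{\ge(0,2)},\qquad \mathfrak q=\mathfrak g^{\ge(0,0)},$$
$$A=N_1\times N_2^\perp\times\mathfrak a\ \subset\ V\times\mathfrak g .$$
These spaces are stable under the parabolic subgroup $Q$ with Lie algebra $\mathfrak q$. We have $\mathfrak a\subset\mathcal N$ and $\mathfrak aN_1\subset N_2$.

It follows that $\mu$ is a section of the vector bundle with fibre $\mathfrak a^\perp$ over $G\times_Q(N_1\times N_2^\perp)$. Take $\lambda=0$, and let $b$ lie in $R(Q)$ or $H^*(BQ;\mathbb Q)$. Multiply the localized Euler class of this section by $b$, push forward to $\mu^{-1}(0)$, and restrict to $Y$. This defines a class $c_h(b)$ on $X$. For $h=0$ we get $c_0=\kappa$.

**Theorem B (generators).** *Let $U$ and $V$ be arbitrary, and let $\theta$ be regular.*

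1. *$K^1(X)=0$, the group $K^0(X)$ is free abelian, and $H^{\rm odd}(X;\mathbb Q)=0$.*
2. *$K^*(X)$ has a filtration indexed by the nilpotent orbits, whose first term is the image of $\kappa$. The graded piece attached to $Ge$ is a quotient of $\widetilde K^*_{U_e}(S^{D_e})$. Here $U_e$ is a maximal compact subgroup of $G_e$, and $D_e$ is a real form of the $U_e$-module $V/\ker e$. The same holds in rational cohomology, up to even shifts.*
3. *In the cotangent case, the classes $c_h(b)$ span $K^0(X)$ over $\mathbb Z$ and $H^*(X;\mathbb Q)$ over $\mathbb Q$. One $h$ for each nilpotent orbit suffices.*

For the relations, let $S=S^1\times S^1$ act on $N$, $N^*$ and $\mathfrak g$ by $t_1$, $t_2$ and $(t_1t_2)^{-1}$. Let $R_T$ be the Laurent polynomial ring $R(T\times S_{\mathbb C})$ or the polynomial ring $H^*(B(T\times S_{\mathbb C});\mathbb Q)$, and put $R=R_T^W$. The Euler class $\operatorname{eu}$ of a representation is $\prod(1-\chi^{-1})$, respectively $\prod\chi$, the product being over its weights. For a datum define the ideal
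$$J(\lambda,h)=\Big\{\sum_{w\in W/W_Q}w\Big(b\,\frac{\operatorname{eu}((V\times\mathfrak g)/A)}{\operatorname{eu}(\mathfrak g/\mathfrak q)}\Big)\ :\ b\in R_T^{W_Q}\Big\}\subset R .$$
In the denominator, $S$ acts trivially on $\mathfrak g/\mathfrak q$. Only finitely many ideals occur. The ideal $J(0,0)$ is generated by $\Delta=\operatorname{eu}(\mathfrak g)$. Put
$$\mathcal M=\sum_hJ(0,h),\qquad \mathcal I=\sum_{\langle\theta,\lambda\rangle<0}\ \sum_hJ(\lambda,h).$$

**Theorem C (relations).** *In the cotangent case $\mathcal I\subset\mathcal M$, and there is an isomorphism of $R$-modules from $\mathcal M/\mathcal I$ to $K_S^0(X)$, respectively $H_S^*(X;\mathbb Q)$, sending $b\Delta$ to $\kappa(b)$. Thus the $S$-equivariant Kirwan map satisfies*
$$\ker\kappa=\{b\in R:b\Delta\in\mathcal I\},\qquad \operatorname{coker}\kappa=\mathcal M/(\mathcal I+R\Delta).$$
*The nonequivariant groups of $X$ are obtained by reducing $\mathcal M/\mathcal I$ modulo the augmentation ideal of $S$.*

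For a torus, this is the familiar presentation by the relations $\operatorname{eu}(V^{\lambda<0})$ with $\langle\theta,\lambda\rangle<0$. It is the hyperkähler counterpart of the toric presentation in [HL2].

Write $\operatorname{rk}\xi$ for the rank of $\xi\in\mathfrak g$ acting on $N$. Call $e\in\mathcal N$ *flexible* if it is a limit of elements $\xi$ with $\operatorname{rk}\xi=\operatorname{rk}e$ and $\theta(\xi)\ne0$. Otherwise call it *rigid*. Replacing $N$ by $N^{\oplus m}$ does not change these notions.

**Theorem D (criterion).** *Consider rational cohomology in the cotangent case.*

1. *If $\theta$ is regular and every nonzero nilpotent element is flexible, then $\kappa$ is surjective.*
2. *Let $e\neq0$ be rigid and let $m>\dim\mathcal N-\dim Ge$. If $\theta$ is regular for $N^{\oplus m}$, then the Kirwan map for $N^{\oplus m}$ is not surjective in degree $2(m\operatorname{rk}e-\dim Ge)$.*

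So flexibility is necessary and sufficient for $N^{\oplus m}$ whenever $m\ge\dim G$. If $G$ has semisimple rank one, it is necessary and sufficient for $N$ itself. We do not claim necessity for small $m$ in higher rank, where the cokernel is instead given by Theorem C. Also, Theorem C determines the whole ring structure only when $\kappa$ is surjective.

### 1.4. Method and credit

We apply Kirwan's argument to $V\times\mathfrak g$, with supports in the set where $\xi$ is nilpotent and $\operatorname{Re}\langle\mu(v),\xi\rangle\ge0$. This set is defined by invariant functions, so the Atiyah–Bott lemma still applies. Over the semistable locus we obtain the cohomology of $X$. Over the whole space we obtain a group filtered by nilpotent orbits.

Passing to the function $\langle\mu(v),\xi\rangle$ is the *dimensional reduction* used by Davison [Da] and Halpern-Leistner–Sam [HaS]. Surjectivity theorems whose source is built from the singular stack $[\mu^{-1}(0)/G]$ appear in [Da, Ha]. A version with nilpotent microlocal support, for sheaves on surfaces, appears in [DHKSV]. The description of kernels by parabolic induction is in the spirit of [FR]. Lemma 5.3 adapts torsion-freeness arguments from [SV, Da, Gu].

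## 2. Tools

From now on, $S$ is any subtorus of $S^1\times S^1$ in the cotangent case, and $S$ is trivial otherwise. Put $\Gamma=U\times S$. Let $E$ denote representable $K_\Gamma^*$ or $H_\Gamma^*(-;\mathbb Q)$, and let $R=E(\mathrm{pt})$. We usually suppress even degree shifts. A group is *even* if its odd part vanishes. Subsets, neighbourhoods, metrics and homotopies are $\Gamma$-invariant.

For closed $Z$, write $E_Z(B)=E(B,B\setminus Z)$. For closed $Z'\subset Z$ there is a long exact sequence
$$\cdots\to E_{Z'}(B)\to E_Z(B)\to E_Z(B\setminus Z')\to\cdots.\tag{2.1}$$

We use Gysin maps $\pi_*:E_{\pi^{-1}Z}(B')\to E_Z(B)$ for projective maps $\pi:B'\to B$ of smooth varieties. They are functorial and commute with transverse base change. If $\pi$ is a closed embedding and $Z\subset B'$, then $\pi_*$ is the Thom isomorphism.

**Lemma 2.1** (Atiyah–Bott; compare [HL1]). *Let a compact Lie group $H$ act on a semialgebraic pair $(B,B')$, with a central circle acting trivially. Let $\nu$ be a complex $H$-bundle on $B$ on which the circle has no zero weight. Then multiplication by $\operatorname{eu}(\nu)$ is injective on $H_H^*(B,B';\mathbb Q)$. On $K_H^*(B,B')$ it is a split injection of abelian groups.*

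*Proof.* The pair has the homotopy type of a finite $H$-CW pair [PS], and we may assume that $B/H$ is connected.

The cohomology is $H^*_{H/S^1}(B,B';\mathbb Q)[u]$, where $u$ is the Chern class of a character that is nontrivial on the circle. The Euler class is a polynomial in $u$ whose leading coefficient is a nonzero constant.

The $K$-theory is the direct sum of its weight components for the circle. The highest and lowest components of the Euler class are, up to sign, classes of line bundles. So multiplication is injective. If these components have weights differing by $\eta$, division with remainder shows that any $\eta$ consecutive weight components form a complement to the image. ∎

**Lemma 2.2** (dimensional reduction). *Let $M''$ be a representation, let $s:M'\to(M'')^*$ be an equivariant map, and let $D\subset M'$ be closed. Put*
$$Z=\{(x,\eta)\in D\times M'':\operatorname{Re}\langle s(x),\eta\rangle\ge0\}.$$

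1. *Projection induces an isomorphism $E_{D\cap s^{-1}(0)}(M')\cong E_Z(M'\times M'')$.*
2. *Suppose that $M'$ is a representation, $s$ is polynomial and $D$ is $G$-stable. Let $Q$ be parabolic, and let $A'\subset D$ and $A''\subset M''$ be $Q\times S$-stable linear subspaces with $\langle s(A'),A''\rangle=0$. Then the Gysin image of $b\in E(G/Q)$ from $G\times_Q(A'\times A'')$ corresponds to the Gysin image of $ub\operatorname{eu}(s)$ from $G\times_QA'$. Here $\operatorname{eu}(s)$ is the localized Euler class of $s$ as a section of $(A'')^\perp$, and $u\in E(G/Q)$ is a unit.*

*Proof.* (1) Put $\sigma(x)=(x,-s(x)^\sharp)$, where $\sharp$ is Hermitian duality. Both $\sigma$ and the projection are maps of the relevant pairs. The complement of $Z$ has convex fibres over $M'$, so they are homotopy inverse.

(2) Factor the first map through $(G\times_QA')\times M''$. The inclusion into this space sends $b$ to $b$ times the Thom class of $M''/A''$. The remaining Gysin map commutes with pullback by the projection, and hence with $\sigma^*$. Finally, $-\sharp$ induces an antilinear isomorphism $(A'')^\perp\to M''/A''$, which identifies the Thom classes up to a unit. ∎

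### Kirwan's theorem with supports

Let $M$ be a representation of $G\times S$. A cocharacter $\lambda$ of $T$ determines a parabolic subgroup $P$ with Levi subgroup $L$, a projection $p:M^{\lambda\ge0}\to M^\lambda$, and a projective map $\pi:G\times_PM^{\lambda\ge0}\to M$. We use two standard facts, due to Kempf, Hesselink, Kirwan and Ness. See [Ki], and [Ho] for the affine case.

**(S1)** There are $G\times S$-stable open sets $M=M_1\supset\dots\supset M_{n+1}=M^{ss}$ with smooth strata $\Sigma_i=M_i\setminus M_{i+1}$. For each $i$ there is a $\lambda$ with $\langle\theta,\lambda\rangle<0$ such that $\pi$ restricts to an isomorphism
$$\pi^{-1}(M_i)=G\times_Pp^{-1}(M^{\lambda,ss})\ \xrightarrow{\ \sim\ }\ \Sigma_i .$$
Here $M^{\lambda,ss}$ is the semistable locus of $M^\lambda$ for a certain character of $L$.

**(S2)** Let $\varphi:M\to\mathfrak u^*$ be the real moment map, shifted by $\theta$. The downward gradient flow of $|\varphi|^2$ exists for all positive time and preserves $G$-orbits. Along semistable trajectories, $\varphi\to0$. For small $\varepsilon$, the set $\{|\varphi|<\varepsilon\}$ lies in $M^{ss}$.

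Let $Z\subset M$ be closed, semialgebraic and *saturated*, meaning that it is a union of fibres of $M\to\operatorname{Spec}\mathbb C[M]^G$. Then $Z\cap M^{\lambda\ge0}=p^{-1}(Z\cap M^\lambda)$. Writing $E^L$ for the $(U\cap L)\times S$-equivariant theory, we obtain a map
$$\operatorname{Ind}_\lambda:\ E^L_Z(M^\lambda)\cong E_{\pi^{-1}Z}(G\times_PM^{\lambda\ge0})\xrightarrow{\ \pi_*\ }E_Z(M).$$

**Proposition 2.3.** *The restriction $E_Z(M)\to E_Z(M^{ss})$ is surjective, and in $K$-theory it splits additively. Its kernel is the sum of the images of $\operatorname{Ind}_\lambda$ over all $\lambda$ with $\langle\theta,\lambda\rangle<0$.*

*Proof.* By (2.1) and the Thom isomorphism there are long exact sequences
$$\cdots\to E_Z(\Sigma_i)\to E_Z(M_i)\to E_Z(M_{i+1})\to\cdots .$$
By (S1) and saturation, $E_Z(\Sigma_i)=E^L_Z(M^{\lambda,ss})$. The first map followed by restriction to $\Sigma_i$ is multiplication by the Euler class of the normal bundle. Along $M^{\lambda,ss}$ this bundle is a quotient of $M/M^{\lambda\ge0}$, so it has negative $\lambda$-weights. By Lemma 2.1 the first map is injective, and it is split in $K$-theory. This proves the first assertion.

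If $\langle\theta,\lambda\rangle<0$, the image of $\pi$ is unstable, so $\operatorname{Ind}_\lambda$ lands in the kernel. Conversely, suppose that a class vanishes on $M_{i+1}$. Its restriction to $M_i$ comes from $E_Z^L(M^{\lambda,ss})$. By the first assertion applied to $L$, that element extends to some $\beta\in E^L_Z(M^\lambda)$. Subtracting $\operatorname{Ind}_\lambda\beta$ gives a class that vanishes on $M_i$. Descending induction on $i$ finishes the proof. ∎

## 3. The surjectivity theorem

Put $M=V\times\mathfrak g$ and $f(v,\xi)=\langle\mu(v),\xi\rangle$. The function $f$ is $G\times S$-invariant. For a closed $G$-stable subset $\Lambda\subset\mathcal N$, define
$$Z=\{\operatorname{Re}f\ge0\},\qquad Z_\Lambda=Z\cap(V\times\Lambda),\qquad F(\Lambda)=E_{Z_\Lambda}(M).$$
Since $\theta$ is regular, $\mu$ is a submersion along $Y$. Lemma 2.2 and the Thom isomorphism give
$$E_Z(V^{ss}\times\mathfrak g)\cong E_Y(V^{ss})\cong E(Y).$$
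By enlarging supports and restricting, we get an $R$-linear map
$$\Psi:F(\mathcal N)\to E(Y).$$
In cohomology it lowers degree by $2\dim G$. The module $F(\{0\})$ is free over $R$ on the Thom class of $V\times0$. By Lemma 2.2(2), the composite $F(\{0\})\to F(\mathcal N)\to E(Y)$ is $\kappa$ times a unit of $R$. We rescale $\Psi$ so that it is $\kappa$.

**Theorem 3.1.** *The map $\Psi$ is surjective, and in $K$-theory it splits additively. Its kernel is the sum of the images of $\operatorname{Ind}_\lambda$ with $\langle\theta,\lambda\rangle<0$.*

*Proof.* The set $Z_{\mathcal N}$ is saturated. By Proposition 2.3, it suffices to show that both maps
$$E_{Z_{\mathcal N}}(M^{ss})\to E_Z(M^{ss})\to E_Z(V^{ss}\times\mathfrak g)\tag{3.1}$$
are isomorphisms. Note that $M^{ss}$ is in general larger than $V^{ss}\times\mathfrak g$.

*Step 1: $\operatorname{Crit}(f)\cap M^{ss}=Y\times0$.*

The critical equations are $\mu(v)=0$ and $\xi v=0$. Let $(v,\xi)$ be a critical point with $v$ unstable. Apply (S1) to $V$. After conjugation, $v\in V^{\lambda\ge0}$ and $G_v\subset P$, for some $\lambda$ with $\langle\theta,\lambda\rangle<0$. Then $\xi\in\operatorname{Lie}P$, so $(v,\xi)$ lies in $M^{\lambda\ge0}$ and is unstable. Hence a semistable critical point has $v\in Y$, and then $\xi\in\operatorname{Lie}G_v=0$. The reverse inclusion is clear.

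*Step 2: only critical points contribute near a compact set.*

For a compact set $C\subset f^{-1}(0)$, put $\Phi(C)=\varinjlim E_Z(O)$, where $O$ runs over the open neighbourhoods of $C$. We claim that restriction gives
$$\Phi(C)\cong\Phi(C\cap\operatorname{Crit}f).\tag{3.2}$$

Suppose first that $C$ contains no critical point. Given $O$, the downward gradient flow of $\operatorname{Re}f$ moves $C$ into $O\setminus Z$ in a short time, without leaving $O$. It does the same to a smaller neighbourhood $O'$, and it preserves the complement of $Z$. So $E_Z(O)\to E_Z(O')$ is zero, and $\Phi(C)=0$.

In general, write $C=C_\varepsilon\cup C^\varepsilon$, where $|df|\le\varepsilon$ on the first set and $|df|\ge\varepsilon$ on the second. The Mayer–Vietoris sequences of neighbourhoods pass to the limit. Since $\Phi$ vanishes on $C^\varepsilon$ and on $C_\varepsilon\cap C^\varepsilon$, we get $\Phi(C)\cong\Phi(C_\varepsilon)$. Letting $\varepsilon\to0$ proves (3.2).

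*Step 3: reduction to a compact set.*

Choose nonconstant generators $p_j$ of $\mathbb C[M]^G$ that are homogeneous in $v$, homogeneous in $\xi$, and eigenvectors for $S$. Put $\rho=\max_j|p_j|^{1/\deg p_j}$.

The map $(\rho,\varphi)$ is proper. Indeed, let $\varphi_0$ be the unshifted moment map. The function $\rho^2+|\varphi_0|$ is homogeneous of degree two. It vanishes only at the origin, because a zero of $\varphi_0$ has a closed orbit, whereas a zero of $\rho$ has the origin in its orbit closure.

We will use the following remark. Let $B'\subset B$, and suppose that the identity of $B$ is homotopic to a map into $B'$, through maps preserving both $B'$ and $B\setminus Z$. Then $E_Z(B)\cong E_Z(B')$. There are two sources of such homotopies.

- Positive rescalings of $v$ and of $\xi$ preserve $M^{ss}$ and $Z$.
- If $B\subset M^{ss}$ is $G$-stable, the flow in (S2) moves $B$ into $B\cap\{|\varphi|<\varepsilon\}$. One flows each point for a sufficiently long time, chosen continuously by a partition of unity.

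Let $C=\{\rho=0,\ \varphi=0\}$, a compact subset of $f^{-1}(0)\cap M^{ss}$. By properness, the sets $O_\varepsilon=\{\rho<\varepsilon,\ |\varphi|<\varepsilon\}$ form a neighbourhood basis of $C$. Shrinking and then flowing shows that $E_Z(M^{ss})\cong E_Z(O_\varepsilon)$ for small $\varepsilon$. With Steps 1 and 2 this gives
$$E_Z(M^{ss})\cong\Phi(C)\cong\Phi(C_Y),\qquad C_Y=C\cap(Y\times0).\tag{3.3}$$

*Step 4: the second map in (3.1).*

The set $C_Y$ has a neighbourhood basis of products $O\times(\text{ball})$ with $O\subset V^{ss}$. Since $Z$ is conic in $\xi$, Lemma 2.2 gives
$$E_Z(O\times\text{ball})\cong E_Z(O\times\mathfrak g)\cong E(O\cap Y).$$
Thus the restriction $E_Z(V^{ss}\times\mathfrak g)\to\Phi(C_Y)$ is identified with $E(Y)\to\varinjlim E(O\cap Y)$. This is an isomorphism, because the homotopies of Step 3 preserve $Y\times0$. By (3.3), the second map in (3.1) is an isomorphism.

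*Step 5: the first map in (3.1).*

By (2.1) and excision, we must show that $E_Z(M^\circ)=0$, where $M^\circ=M^{ss}\cap\{\xi\notin\mathcal N\}$.

Let $\rho_0$ be the maximum of $|p_j|^{1/\deg p_j}$ over the generators that do not involve $v$. Its zero set is $V\times\mathcal N$. Let $\rho_1$ be the maximum of $|p_j|^{1/\deg_vp_j}$ over the other generators. The compact set
$$C'=\{\rho_0=1,\ \rho_1=0,\ \varphi=0\}$$
lies in $f^{-1}(0)$, since $f$ has positive degree in $v$. It has the neighbourhood basis
$$O'_\varepsilon=\{|\log\rho_0|<\varepsilon,\ \rho_1<\varepsilon,\ |\varphi|<\varepsilon\}.$$
On $M^\circ$, first rescale $\xi$ towards $\rho_0=1$. Then shrink $v$, which leaves $\rho_0$ unchanged. Then apply the flow. This gives $E_Z(M^\circ)\cong\Phi(C')$. By Step 1 the set $C'$ contains no critical point, so $\Phi(C')=0$. ∎

## 4. The filtration by nilpotent orbits

For closed $G$-stable sets $\Lambda'\subset\Lambda\subset\mathcal N$, put
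$$F(\Lambda\setminus\Lambda')=E_{Z_\Lambda}\big(V\times(\mathfrak g\setminus\Lambda')\big).$$
By excision this depends only on $\Lambda\setminus\Lambda'$. These groups do not involve $\theta$.

**Lemma 4.1.** *For every nilpotent orbit $\mathcal O$, the group $F(\mathcal O)$ is even. In $K$-theory it is free abelian.*

*Proof.* By the Thom isomorphism, $F(\mathcal O)=E_Z(V\times\mathcal O)$. For $\xi\in\mathcal O$, the real quadratic form $\operatorname{Re}f(-,\xi)$ has radical $\ker\xi$. Let $D_\xi$ be the sum of its negative eigenspaces. Then $V=D_\xi\oplus iD_\xi\oplus\ker\xi$. Linear contraction identifies $F(\mathcal O)$ with $E(D,D\setminus0)$, where $D\to\mathcal O$ is the resulting real vector bundle.

By Mostow's theorem [Mo], $\mathcal O$ retracts equivariantly onto an orbit $\Gamma e$ such that $\Gamma_e$ is maximal compact in $(G\times S_{\mathbb C})_e$. Hence
$$F(\mathcal O)\cong\widetilde K^*_{\Gamma_e}(S^{D_e})\quad\text{or}\quad\widetilde H^*_{\Gamma_e}(S^{D_e};\mathbb Q).\tag{4.1}$$

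In the cotangent case, projection identifies $D_e$ with the complex representation $N/\ker(e|_N)$. Then (4.1) is $R(\Gamma_e)$ or $H^*(B\Gamma_e;\mathbb Q)$, and we are done.

In the general case $\Gamma=U$. Choose an $\mathfrak{sl}_2$-triple through $e$ whose centralizer contains $U_e$, and let $z\in G$ be the image of $-1\in SL_2$. This element has order at most two and is central in that centralizer, so it is a central element of $U_e$. Split $D_e=D_+\oplus D_-$ into eigenspaces of $z$.

Write $V=\bigoplus_n\operatorname{Sym}^n\mathbb C^2\otimes V_n$. As a $U_e$-module, $D_+\otimes\mathbb C=\bigoplus_{n\text{ even}}V_n^{\oplus n}$. This is twice a self-dual module, so $D_+$ admits an invariant complex structure. By the Thom isomorphism we may replace $D_e$ by $D_-$.

In cohomology, (4.1) is then the module of $\pi_0(U_e)$-invariants in $H^*(BU_e^\circ;\mathbb Q)$ twisted by the orientation character of $D_-$, with degrees shifted by $\dim D_-$. The element $z$ acts on the twisted module by $(-1)^{\dim D_-}$. So the group is zero if $\dim D_-$ is odd, and it is even otherwise.

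In $K$-theory, (4.1) is the $K$-theory of the graded $C^*$-algebra $\mathrm{Cl}(D_-)\rtimes U_e$, where $\mathrm{Cl}$ is the complex Clifford algebra; see [Kar] and [Bl, §20]. The grading is conjugation by the involution $z$. It is therefore inner, and the graded $K$-theory equals the ungraded $K$-theory [Bl, §§14, 17]. The algebra is a direct sum of matrix algebras, so $K_0$ is free and $K_1=0$. ∎

There are finitely many nilpotent orbits. By (2.1) and induction, all the groups $F(\Lambda\setminus\Lambda')$ are even, and they are free in $K$-theory. We obtain short exact sequences
$$0\to F(\Lambda')\to F(\Lambda)\to F(\Lambda\setminus\Lambda')\to0.\tag{4.2}$$
We regard each $F(\Lambda)$ as a submodule of $F(\mathcal N)$.

**Proof of Theorem B(1), (2).** By Theorem 3.1, $E(Y)$ is a quotient of $F(\mathcal N)$, and in $K$-theory it is a direct summand. This gives (1). For (2), order the orbits so that the partial unions $\Lambda$ are closed, filter by the submodules $\Psi(F(\Lambda))$, and apply (4.1) and (4.2). ∎

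## 5. Generators and relations

For the rest of the paper, $V=N\oplus N^*$. The function $f=\langle y,\xi x\rangle$ is also linear in $y$, so Lemma 2.2 gives
$$F(\Lambda)\cong E_{I_\Lambda}(N\times\mathfrak g),\qquad I_\Lambda=\{(x,\xi):\xi\in\Lambda,\ \xi x=0\}.\tag{5.1}$$
The same holds for locally closed $\Lambda$, over the appropriate open subset of $\mathfrak g$. Over an orbit, $I_{\mathcal O}$ is a vector bundle, and $F(\mathcal O)\cong E(\mathcal O)$.

Fix a datum $(\lambda,h)$, and put $R_Q=E(G/Q)$. The set $G\mathfrak a\subset\mathcal N$ is closed, and $f$ vanishes on $A$. So the Gysin map of $G\times_QA\to M$ defines classes
$$[\lambda,h;b]\in F(G\mathfrak a),\qquad b\in R_Q.$$
Put $r(\lambda,h)=\dim N-\dim N_1+\dim N_2$. Let $e'\in\mathfrak g^{(0,2)}$ be the raising element of the triple. Counting irreducible $\mathfrak{sl}_2$-summands of $N^\lambda$ gives
$$\dim N-r(\lambda,h)=\dim N^{(0,0)}+\dim N^{(0,-1)}=\dim\ker(e'|_{N^\lambda}).\tag{5.2}$$

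**Lemma 5.1.** *Every element of $\Lambda=G\mathfrak a$ has rank at most $r=r(\lambda,h)$. Let $\Lambda^\circ\subset\Lambda$ be the open subset where the rank equals $r$. Let $\widetilde I$ be the pullback of the vector bundle $I_{\Lambda^\circ}$ under $G\times_Q(\mathfrak a\cap\Lambda^\circ)\to\Lambda^\circ$. Then the image of $[\lambda,h;b]$ in $F(\Lambda^\circ)$ is the pushforward of $ub$ along the proper surjection $\widetilde I\to I_{\Lambda^\circ}$, where $u\in R_Q$ is a unit.*

*Proof.* For $\xi\in\mathfrak a$, the map $\xi:N_1\to N_2$ has a kernel of dimension at least $\dim N-r$. Hence $\operatorname{rk}\xi\le r$. If equality holds, this map is onto and its kernel is all of $\ker(\xi|_N)$.

By Lemma 2.2(2), the class $[\lambda,h;b]$ corresponds under (5.1) to the pushforward of $ub$ times the localized Euler class of the section $\xi x\in N_2$ on $G\times_Q(N_1\times\mathfrak a)$. Over $\Lambda^\circ$ this section is transverse, and its zero set is $\widetilde I$. ∎

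**Lemma 5.2.**

1. *Suppose that $G\times_Q\mathfrak a$ maps birationally onto the closure of $\mathcal O=Ge$, and that $r(\lambda,h)=\operatorname{rk}e$. Then $b\mapsto[\lambda,h;b]$ maps $R_Q$ onto $F(\mathcal O)$.*
2. *For closed $\Lambda$, the group $F(\Lambda)$ is spanned by the classes $[0,h;b]$, with one $h$ for each orbit in $\Lambda$.*

*Proof.* (1) By equivariance, the birational map is an isomorphism over $\mathcal O$. So $\mathcal O=G\times_Q(\mathfrak a\cap\mathcal O)$, and $\mathfrak a\cap\mathcal O$ is an open orbit of $Q\times S_{\mathbb C}$ in the vector space $\mathfrak a$. Let $H$ be its stabilizer. By Lemma 5.1, our map is, up to a unit, the restriction from $R_Q$ to $R(H)$ or $H^*(BH;\mathbb Q)$.

In equivariant algebraic $K_0$ and in equivariant Chow groups, a vector space has the same groups as a point, and restriction to an open subset is surjective [Th, EG]. The groups of the orbit are $R(H)$ and $CH^*(BH)$. Finally, $CH^*(BH)\otimes\mathbb Q=H^*(BH;\mathbb Q)$ for every complex linear algebraic group [To]. This proves (1).

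(2) Let $h$ be a neutral element for $e$. For the datum $(0,h)$, the map $G\times_Q\mathfrak a\to\overline{Ge}$ is the Jacobson–Morozov resolution. It is birational because $Qe$ is open in $\mathfrak a$ and $G_e\subset Q$; see [CM]. By (5.2), $r(0,h)=\operatorname{rk}e$. Now apply (1) and (4.2). ∎

**Proof of Theorem B(3).** By Lemma 2.2(2), applied in the variable $\xi$, we have $\Psi[0,h;b]=c_h(ub)$ for a unit $u$. The result follows from Theorem 3.1 and Lemma 5.2(2). ∎

Now apply Lemma 5.2(2) to the Levi subgroup $L$ of $\lambda$, acting on $N^\lambda$. The subspace $A$ of the datum $(\lambda,h)$ is the inverse image, under $M^{\lambda\ge0}\to M^\lambda$, of the subspace of the datum $(0,h)$ for $L$. By functoriality of Gysin maps, $\operatorname{Ind}_\lambda[0,h;b]_L=[\lambda,h;b]$. Theorem 3.1 therefore gives
$$\ker\Psi=\operatorname{span}\big\{[\lambda,h;b]:\langle\theta,\lambda\rangle<0\big\}.\tag{5.3}$$

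**Lemma 5.3.** *If $S=S^1\times S^1$, the map $F(\mathcal N)\to E(M)=R$ that forgets supports is injective.*

*Proof.* By (5.1), the map factors as
$$E_{I_{\mathcal N}}(N\times\mathfrak g)\to E_{\mathcal N}(\mathfrak g)\to E(\mathfrak g),$$
where the first arrow is restriction to $x=0$. The first two groups are filtered by orbits as in (4.2), the second being the case $N=0$.

On the piece $E(\mathcal O)$, the first arrow is multiplication by the Euler class of the bundle $N/\ker\xi$. The circle $\{(t,t^{-1})\}\subset S$ acts trivially on $\mathcal O$ and with weight one on this bundle. So the first arrow is injective by Lemma 2.1.

Let $d_1,\dots,d_l$ be the degrees of basic invariants of $\mathfrak g$, and put $q=t_1t_2$. The nonvanishing sets of these invariants cover $\mathfrak g\setminus\mathcal N$. On the $i$-th set, the line bundle $q^{d_i}$ is equivariantly trivial. Hence $\prod_i\operatorname{eu}(q^{d_i})$ annihilates $E(\mathfrak g\setminus\mathcal N)$, and so it annihilates the kernel of the second arrow.

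On the other hand, each group $\Gamma_e$ in (4.1) surjects onto $S$, because nilpotent orbits are conic. So $q$ is nontrivial on some central circle of $\Gamma_e$. By Lemma 2.1, the same product acts injectively on every $E(\mathcal O)$, and hence on $E_{\mathcal N}(\mathfrak g)$. Thus the second arrow is injective. ∎

**Proof of Theorem C.** By the fixed point formula on $G/Q$, the image of $[\lambda,h;b]$ in $R$ is the sum appearing in the definition of $J(\lambda,h)$. Lemmas 5.2 and 5.3 identify $F(\mathcal N)$ with $\mathcal M$, and (5.3) identifies $\ker\Psi$ with $\mathcal I$. The Thom class of $V\times0$ maps to $\Delta$. This proves the equivariant statements.

Let $t$ be a primitive character of a subtorus $S$. Since $E(Y)$ is even, the Gysin sequence of the circle bundle of $t$ identifies the $U\times\ker t$-equivariant group of $Y$ with $E(Y)/\operatorname{eu}(t)E(Y)$. Applying this twice proves the last assertion. ∎

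## 6. The criterion

In this section $S$ is trivial and $E$ is rational cohomology.

**Lemma 6.1.** *A nilpotent element $e$ is flexible if and only if there is a datum with*
$$\langle\theta,\lambda\rangle<0,\qquad e\in G\mathfrak a,\qquad r(\lambda,h)=\operatorname{rk}e .$$

*Proof.* Given such a datum, conjugate $e$ into $\mathfrak a$, and regard $\lambda$ as an element of $\mathfrak t$. The element $e+t\lambda$ maps $N_1$ into $N_2$, so its rank is at most $\operatorname{rk}e$. For small $t$, equality holds by semicontinuity. Also $\theta(e+t\lambda)\ne0$ for $t\ne0$. Hence $e$ is flexible.

Conversely, let $\xi_n\to e$ with $\operatorname{rk}\xi_n=\operatorname{rk}e$ and $\theta(\xi_n)\ne0$. Conjugate $\xi_n$ to an element with Jordan decomposition $s_n+e_n$, where $s_n\in\mathfrak t$. After passing to a subsequence, the set of roots and weights of $N$ vanishing on $s_n$ is independent of $n$. Let $\mathfrak z\subset\mathfrak t$ be their common kernel, and let $L$ be the common centralizer of the $s_n$. Since $L$ has finitely many nilpotent orbits, we may also assume that $e_n=e'$ is constant and has a neutral element $h\in\mathfrak t$ in $\operatorname{Lie}L$.

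The subspace $\mathfrak z$ is rational and $\theta|_{\mathfrak z}\neq0$. Choose a cocharacter $\lambda\in\mathfrak z$ with $\langle\theta,\lambda\rangle<0$ on which no further root or weight vanishes. Then $(\lambda,h)$ is a datum, and (5.2) gives $r(\lambda,h)=\operatorname{rk}\xi_n=\operatorname{rk}e$.

The subspace $\mathfrak z\oplus\mathfrak a$ is $Q$-stable, so $G(\mathfrak z\oplus\mathfrak a)$ is closed. It contains all the $\xi_n$, and hence it contains $e$. The semisimple part of an element of $\mathfrak z\oplus\mathfrak a$ is conjugate to its $\mathfrak z$-component. Therefore $e\in G\mathfrak a$. ∎

**Lemma 6.2.** *In the notation of Lemma 5.1, the map $b\mapsto[\lambda,h;b]$ sends $R_Q$ onto $F(\Lambda^\circ)$.*

*Proof.* By (5.1), $F(\Lambda^\circ)$ is the rational equivariant Borel–Moore homology of $I_{\Lambda^\circ}$. The generators in Lemma 5.2(2) are pushforwards of localized top Chern classes, multiplied by Chern classes. Together with (4.2), this shows that $F(\Lambda^\circ)$ is spanned by equivariant algebraic cycles.

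The proper surjection $\widetilde I\to I_{\Lambda^\circ}$ induces a surjection on rational equivariant Chow groups. The variety $\widetilde I$ is a vector bundle over an open subset of $G\times_Q\mathfrak a$, so its rational equivariant Chow ring is a quotient of $R_Q$. Now apply Lemma 5.1. ∎

**Proof of Theorem D(1).** Put $\mathcal N_r=\{\xi\in\mathcal N:\operatorname{rk}\xi\le r\}$. We prove by induction on $r$ that
$$F(\mathcal N_r)\subset F(\{0\})+\ker\Psi.$$
The induction starts with $\mathcal N_{-1}=\varnothing$. By Lemma 5.2(2), $F(\mathcal N_r)$ is the sum of the groups $F(\overline{Ge})$ with $e\in\mathcal N_r$. So it suffices to treat $e\ne0$ of rank $r$.

Choose a datum for $e$ as in Lemma 6.1. Lemma 6.2, together with (4.2) and (5.3), gives
$$F(\overline{Ge})\subset F(G\mathfrak a)\subset\ker\Psi+F(\mathcal N_{r-1}).$$
This completes the induction. Since $\Psi$ is surjective, so is $\kappa$. ∎

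**Proof of Theorem D(2).** Form $F$ and $\Psi$ using $N^{\oplus m}$, but continue to compute $\operatorname{rk}$ and $r(\lambda,h)$ on $N$. Shift the grading of $F$ so that $\Psi$ preserves degree. A dimension count shows that $[\lambda,h;b]$ has degree
$$\deg b+2\big(m\,r(\lambda,h)-\dim(G\times_Q\mathfrak a)\big).$$
Let $h_e$ be a neutral element for $e$, and put $c=[0,h_e;1]$. This class has degree $2\delta$, where $\delta=m\operatorname{rk}e-\dim Ge$. By Lemma 5.1, its image in $F(Ge)\cong H^*(BG_e;\mathbb Q)$ is nonzero.

Let $\Lambda$ be the union of the nilpotent orbits whose closures do not contain $e$. Both $\Lambda$ and $\Lambda\cup Ge$ are closed, and $0\in\Lambda$. By (4.2), $c\notin F(\Lambda)$.

Consider a datum with $\langle\theta,\lambda\rangle<0$. If $e\notin G\mathfrak a$, its classes lie in $F(\Lambda)$. If $e\in G\mathfrak a$, then $r(\lambda,h)\ge\operatorname{rk}e+1$, by Lemmas 5.1 and 6.1 and the rigidity of $e$. Moreover $\dim(G\times_Q\mathfrak a)\le2\dim G/Q\le\dim\mathcal N$. So in this case its classes have degree at least
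$$2(m\operatorname{rk}e+m-\dim\mathcal N)>2\delta.$$
By (5.3), the part of $F(\{0\})+\ker\Psi$ in degree $2\delta$ lies in $F(\Lambda)$. Hence $\Psi(c)$ is not in the image of $\kappa$. ∎

## 7. Examples and the proof of Theorem A

Call $\theta$ *generic* if every set of weights of $N$ whose span contains $\theta$ spans $\mathfrak t^*$.

A generic $\theta$ is regular for every $N^{\oplus m}$. Indeed, the span of the weights occurring in a semistable vector contains $\theta$, so no nonzero cocharacter of $T$ fixes such a vector. Closed orbits in $V^{ss}$ have reductive stabilizers, which must therefore be finite. Every orbit in $V^{ss}$ has a closed orbit in its closure, so all stabilizers are finite.

### 7.1. Quadrics: proof of Theorem A(1)

The construction is a variant of that in [KP], and the verification does not use the preceding sections. Let $G=SL_2\times\mathbb C^*$, let $\chi$ be the standard character of $\mathbb C^*$, and take
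$$N=(\mathbb C^2\otimes\chi)\oplus(\mathbb C^2)^{\oplus k},\qquad\theta=\chi .$$
Identify $\mathbb C^2$ with its dual using the determinant $[\,,]$. A point of $V$ is then a triple $(x,y,\psi)$. Here $x,y\in\mathbb C^2$ have $\chi$-weights $1$ and $-1$, and $\psi:\mathbb C^2\to\mathbb C^{2k}$ is a linear map to a space with a nondegenerate symmetric form. After scaling this form, the equations $\mu=0$ are
$$[x,y]=0,\qquad(\psi u,\psi u)=[x,u][y,u]\quad\text{for all }u\in\mathbb C^2 .$$

The $SL_2$-invariants are generated by $[x,y]$ and the coordinates of $\psi x$, $\psi y$ and $\Lambda^2\psi$. Only $\psi x$ has positive $\chi$-weight. So a point is semistable exactly when $\psi x\ne0$.

Move $x$ to the first basis vector, and let $p,p'$ be the columns of $\psi$. The equations determine $y$, and the remaining conditions are
$$p\ne0,\qquad(p,p)=(p,p')=0 .$$
The stabilizer $B$ of $x$ is isomorphic to a Borel subgroup of $SL_2$. It acts freely, by $(p,p')\mapsto(ap,\,a^{-1}p'+bp)$. The quotient is the vector bundle $\ell\otimes(\ell^\perp/\ell)$ over the quadric of isotropic lines $\ell\subset\mathbb C^{2k}$. This is the cotangent bundle of the quadric.

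The Kirwan map factors through $H^*(BB;\mathbb Q)$, so its image is generated by the hyperplane class. But the quadric has $b_{2k-2}=2$. Hence $\kappa$ is not surjective in cohomology. By the Chern character, it is not surjective in $K$-theory either. ∎

For $k=2$ this presents $T^*(\mathbb P^1\times\mathbb P^1)$ as a quotient of $\mathbb H^6$. Its second Betti number is $2$, whereas $H^2(BU;\mathbb Q)$ is one-dimensional. For every $k$, the missing degree $2k-2$ is the one given by Theorem D(2).

### 7.2. A compact Kähler quotient: proof of Theorem A(2)

Let $G=GL_2\times\mathbb C^*$ and $k\ge2$, and take
$$N=(\mathbb C^2\otimes\chi)\oplus(\mathbb C^2)^{\oplus k}\oplus\det,\qquad\theta={\det}^2\chi .$$
The weights of $N$ are $a+t,\ b+t,\ a,\ b,\ a+b$. The character $\theta=2a+2b+t$ is not in the span of any two of them, so it is generic.

The action on $V^{ss}$ is free. Otherwise, after conjugation, a nontrivial element of $T$ fixes a semistable vector $v$. The weights occurring in $v$ then span $\mathfrak t^*$ but generate a proper sublattice. Any spanning set of our weights that contains $a$ or $b$ generates the whole lattice. So $v$ has no component in $T^*(\mathbb C^2)^{\oplus k}$. All $SL_2$-invariants of the remaining components have $\chi$-weight zero, which contradicts semistability.

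The scalars of $GL_2$ act on $N$ with positive weights, so the Kähler quotient is projective. It is smooth because the action is free. It is nonempty because $[x,u]\,d$ is a semi-invariant of weight $\theta$, where $x\in\mathbb C^2\otimes\chi$, $u\in\mathbb C^2$ and $d\in\det$.

Let $e\ne0$ be nilpotent, and let $\xi=(\xi',t)$ be a nearby element of the same rank. By semicontinuity, the ranks agree on each summand of $N$. The summand $\det$ gives $\operatorname{tr}\xi'=0$, and the summand $\mathbb C^2$ gives $\det\xi'=0$. So $\xi'$ is nilpotent, and the summand $\mathbb C^2\otimes\chi$ gives $t=0$. Thus $\theta(\xi)=0$, and $e$ is rigid.

Since $Ge$ is dense in $\mathcal N$, Theorem D(2) applies with $m=1$. The Kirwan map is not surjective in degree $2k-2$, and hence it is not surjective in $K$-theory. ∎

### 7.3. Binary forms

Let $G=GL_2$, $\theta=\det$ and $N=\bigoplus_i\operatorname{Sym}^{n_i}\mathbb C^2$, with all $n_i$ odd. No weight is proportional to $\theta$, so $\theta$ is generic. A nonzero nilpotent element is a limit of conjugates of $\operatorname{diag}(t,0)$, and both have rank $\sum n_i$. By Theorem D(1), rational Kirwan surjectivity holds for these hyperkähler analogues of moduli spaces of binary forms.

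### 7.4. Quiver varieties

**Corollary 7.1.** *Let $G=\prod_iGL(V_i)$ act on*
$$N=\bigoplus_{i\to j}\operatorname{Hom}(V_i,V_j)\oplus\bigoplus_i\operatorname{Hom}(W_i,V_i),$$
*for any finite quiver, and let $\theta$ be regular. Then $\kappa$ is surjective in integral $K$-theory. For $S=S^1\times S^1$ there is a ring isomorphism*
$$K_S^0(X)\cong R/\{b:b\Delta\in\mathcal I\}.$$

The surjectivity is the theorem of McGerty and Nevins [MN1]. The following proof is independent of theirs.

*Proof.* All points of $Y$ are stable, so a small rational perturbation of $\theta$ does not change $Y$. We may therefore assume that $\theta\cdot c\ne0$ for every dimension vector $0\ne c\le(\dim V_i)$.

Let $e\ne0$ be nilpotent, and let $c_k$ be the dimension vector of $\ker e^k/\ker e^{k-1}$ on $\bigoplus V_i$. Since $c_2\ne0$, there are distinct integers $a_1=0,a_2,a_3,\dots$ with $\sum a_k\,\theta\cdot c_k<0$. Let $\lambda$ have weight $a_k$ with multiplicity $c_k$.

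For the datum $(\lambda,0)$, the variety $G\times_Q\mathfrak a$ is the cotangent bundle of a product of partial flag varieties. Its block sizes are the column lengths of the Jordan types of $e$, so it maps birationally onto $\overline{Ge}$; see [CM]. Moreover,
$$\dim N^\lambda=\sum_{i\to j}\sum_kc_{k,i}c_{k,j}+\sum_ic_{1,i}\dim W_i=\dim\ker(e|_N).$$
Thus $r(\lambda,0)=\operatorname{rk}e$. Lemma 5.2(1) and (5.3) give
$$F(\overline{Ge})\subset\ker\Psi+F(\overline{Ge}\setminus Ge).$$
By induction on orbits, $F(\mathcal N)=F(\{0\})+\ker\Psi$. So $\kappa$ is surjective, and Theorem C gives its kernel. ∎

## References

[Bl] B. Blackadar, *K-Theory for Operator Algebras*, 2nd ed., Cambridge Univ. Press, 1998.

[CM] D. Collingwood, W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[Da] B. Davison, The integrality conjecture and the cohomology of preprojective stacks, *J. reine angew. Math.* 804 (2023).

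[DHKSV] B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, E. Vasserot, Hecke operators on symplectic surfaces and χ-independence, arXiv:2607.01355.

[EG] D. Edidin, W. Graham, Equivariant intersection theory, *Invent. Math.* 131 (1998).

[FJMR] J. Fisher, L. Jeffrey, A. Malusà, S. Rayan, Kirwan surjectivity and Lefschetz–Sommese theorems for a generalized hyperkähler reduction, arXiv:2305.15651.

[FR] H. Franzen, M. Reineke, Semistable Chow–Hall algebras of quivers and quantized Donaldson–Thomas invariants, *Algebra Number Theory* 12 (2018).

[Gu] D. Gubarevich, Hall induction for cotangent representations and wheel conditions, arXiv:2601.00124.

[Ha] D. Halpern-Leistner, Derived Θ-stratifications and the D-equivalence conjecture, arXiv:2010.01127.

[HaS] D. Halpern-Leistner, S. Sam, Combinatorial constructions of derived equivalences, *J. Amer. Math. Soc.* 33 (2020).

[HL1] M. Harada, G. Landweber, Surjectivity for Hamiltonian G-spaces in K-theory, *Trans. Amer. Math. Soc.* 359 (2007).

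[HL2] M. Harada, G. Landweber, The K-theory of abelian symplectic quotients, *Math. Res. Lett.* 15 (2008).

[Ho] V. Hoskins, Stratifications associated to reductive group actions on affine spaces, *Q. J. Math.* 65 (2014).

[HP] T. Hausel, N. Proudfoot, Abelianization for hyperkähler quotients, *Topology* 44 (2005).

[HS] T. Hausel, B. Sturmfels, Toric hyperkähler varieties, *Doc. Math.* 7 (2002).

[HW] M. Harada, G. Wilkin, Morse theory of the moment map for representations of quivers, arXiv:0807.4734.

[JKK] L. Jeffrey, Y.-H. Kiem, F. Kirwan, On the cohomology of hyperkähler quotients, arXiv:0809.4889.

[Kal] D. Kaledin, Derived equivalences by quantization, *Geom. Funct. Anal.* 17 (2008).

[Kar] M. Karoubi, Equivariant K-theory of real vector spaces and real projective spaces, *Topology Appl.* 122 (2002).

[Ki] F. Kirwan, *Cohomology of Quotients in Symplectic and Algebraic Geometry*, Princeton Univ. Press, 1984.

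[Ko1] H. Konno, Cohomology rings of toric hyperkähler manifolds, *Internat. J. Math.* 11 (2000).

[Ko2] H. Konno, On the cohomology ring of the hyperkähler analogue of the polygon spaces, *Contemp. Math.* 309 (2002).

[KP] H. Kraft, C. Procesi, On the geometry of conjugacy classes in classical groups, *Comment. Math. Helv.* 57 (1982).

[MN1] K. McGerty, T. Nevins, Kirwan surjectivity for quiver varieties, *Invent. Math.* 212 (2018).

[MN2] K. McGerty, T. Nevins, Counterexamples to hyperkähler Kirwan surjectivity, arXiv:1904.12003.

[Mo] G. D. Mostow, Covariant fiberings of Klein spaces II, *Amer. J. Math.* 84 (1962).

[OA] OpenAI, The equivariant cohomological Hikita conjecture for arbitrary quivers, preprint, 2026, github.com/openai/math.

[PS] D. H. Park, D. Y. Suh, Linear embeddings of semialgebraic G-spaces, *Math. Z.* 242 (2002).

[SV] O. Schiffmann, E. Vasserot, On cohomological Hall algebras of quivers: generators, *J. reine angew. Math.* 760 (2020).

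[Th] R. Thomason, Algebraic K-theory of group scheme actions, *Ann. of Math. Stud.* 113 (1987).

[To] B. Totaro, *Group Cohomology and Algebraic Cycles*, Cambridge Univ. Press, 2014, Chapter 2.

[TW] S. Tolman, J. Weitsman, The cohomology rings of symplectic quotients, *Comm. Anal. Geom.* 11 (2003).

[VV] M. Varagnolo, E. Vasserot, The non symmetric Hikita conjecture, arXiv:2611.27331.
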